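\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\1}[1]{\mathbf{1}_{\{#1\}}}

\begin{document}

\title{A Logarithmic Singularity for the Spectral Measure of Sparse Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the limiting spectral measure of the Erd\H{o}s--R\'enyi graph with mean degree $c$ and independent random edge weights, near the origin. Simulations from the early 1990s suggested a singularity resembling that of Dyson's disordered chain, for which the mass of $(0,E]$ is of order $\log^{-2}(1/E)$. We prove that a logarithmic singularity occurs for exactly one mean degree, $c=e$, and that the mass is then asymptotic to an explicit multiple of $\log^{-4}(1/E)$. We also find the scaling function in the critical window, and show that other degree distributions produce the exponents $2+2/k$ for every integer $k\geq1$. The proof combines an exact conservation law for the cavity equation with a ratio limit theorem for its solution.
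\end{abstract}

\section{Introduction}

\subsection{Sparse random matrices}

The weighted Erd\H{o}s--R\'enyi matrix is the $N\times N$ symmetric matrix with zero diagonal and entries
\[
A_{ij}=b_{ij}t_{ij},\qquad i<j,
\]
where the $b_{ij}$ are Bernoulli$(c/N)$ variables, the $t_{ij}$ are copies of a non-zero real random variable $t$, and all are independent. It is the basic model of a random matrix with finitely many non-zero entries per row \cite{RB,MF}. As $N\to\infty$ its empirical spectral distribution converges to a symmetric probability measure $\mu_c$, see \cite{KSV,Bordenave}. There is no closed formula for $\mu_c$.

The origin is a distinguished point of the spectrum, because the graph is locally a tree and hence locally bipartite. The measure $\mu_c$ has an atom there, and the atom is well understood. It is governed by the leaf removal algorithm of Karp and Sipser \cite{KS}, which has a phase transition at $c=e$ \cite{BG,BLS}. Much less is known about the mass \emph{next to} the atom. In their numerical work on sparse random matrices, Evangelou and Economou \cite{EE,Evangelou} reported a density of states diverging roughly like $1/|E|$. The standard example of such a divergence is \textbf{Dyson's singularity} \cite{Dyson}. For the line graph $\Z$ with i.i.d.\ weights, the expected spectral measure satisfies
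\begin{equation}\label{eq:dyson}
\mu((0,E])\sim\frac{\sigma^2}{8\log^2(1/E)},\qquad \sigma^2:=\Var(\log t^2),
\end{equation}
as $E\downarrow0$. This was derived for general weights by Eggarter and Riedinger \cite{ER} and proved by Kotowski and Vir\'ag \cite{KV}. On the other hand, recent non-rigorous studies of the cavity equation at zero energy find power laws, both for weighted Erd\H{o}s--R\'enyi graphs \cite{CSTV} and for weighted regular trees \cite{VKLA}.

The closest rigorous result that we know of is due to Coste and Salez \cite{CS}, and concerns the unweighted graph $t=1$. They prove that $\mu_c((0,E])$ is $o(E)$ when $c<e$ and is not $o(E)$ when $c>e$. Their theorem does not cover $c=e$ or random weights. To our knowledge it has remained open whether a sparse random matrix has a singularity of Dyson's type for any $c$, and if so what its form is. We answer both questions.

\subsection{Results}

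We make two assumptions on the weights, and both are in force throughout the paper.

\begin{assumption}\label{as:moments}
There is a $\delta>0$ such that $\E[|t|^{\delta}]+\E[|t|^{-\delta}]<\infty$.
\end{assumption}

\begin{assumption}\label{as:lattice}
The law of $\log|t|$ is not supported on a set of the form $a+b\Z$.
\end{assumption}

These hold for Gaussian and uniform weights, and more generally whenever $t$ has a bounded density and a finite moment of some positive order. They imply that the variance $\sigma^2$ in \eqref{eq:dyson} is positive and finite. Weights of constant modulus are excluded.

\subsubsection{The singularity at zero}

\begin{theorem}\label{th:main}
The following hold as $E\downarrow0$.
\begin{enumerate}[(i)]
\item If $c=e$, then $\mu_c(\{0\})=3/e-1$ and
\[
\mu_c((0,E])\sim\frac{3\,\Gamma(1/4)^8}{256\,\pi^2e}\cdot\frac{\sigma^4}{\log^4(1/E)}.
\]
\item If $c\neq e$, then $\mu_c((0,E])=O(E^{\theta})$ for some $\theta>0$.
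\end{enumerate}
\end{theorem}

Thus Dyson's law \eqref{eq:dyson} holds for no value of $c$. There is a logarithmic singularity at the Karp--Sipser threshold and nowhere else, its exponent is $4$, and it depends on the weights only through $\sigma$. For Gaussian weights $\sigma^2=\pi^2/2$. Part (i) is our main result, and we make no attempt to optimize $\theta$ in part (ii).

\subsubsection{The critical window}

At energy $E$, the logarithmic behavior persists while $|c-e|$ is of order $\log^{-2}(1/E)$. For $a\in\R$ let
\[
V_a(u)=\frac{u^4}{24}-\frac{au^2}{2}+\frac32\max(a,0)^2 .
\]
The minimum of $V_a$ is zero, so there is a unique $h(a)>0$ such that
\begin{equation}\label{eq:h}
\int_0^\infty\frac{\rmd u}{\sqrt{h(a)+V_a(u)}}=\frac{\sqrt2}{\sigma}.
\end{equation}

\begin{theorem}\label{th:window}
Fix $a\in\R$, and let $\ell=\log(1/E)$ and $c=e(1+a/\ell^2)$. Then as $E\downarrow0$,
\[
\ell^4\,\mu_c((0,E])\to\frac{h(a)}{2e}.
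\]
\end{theorem}

\subsubsection{Other degree distributions}

The Poisson law plays no special role in the critical analysis. Let $\Pi$ be a degree distribution with mean $c\in(0,\infty)$ and generating function $G$. Let $\mu_\Pi$ be the expected spectral measure of the weighted unimodular Galton--Watson tree with degree distribution $\Pi$, which is the local limit of the corresponding configuration model (see Section \ref{sec:trees}). Define
\begin{equation}\label{eq:fF}
g=G'/c,\qquad f(q)=g(1-q),\qquad F=f\circ f .
\end{equation}

\begin{definition}
The distribution $\Pi$ is \textit{critical} if $F$ has a unique fixed point $y$ in $[0,1]$ and $f'(y)=-1$.
\end{definition}

We check in Section \ref{sec:M} that a critical distribution satisfies
\begin{equation}\label{eq:order}
F(y+z)=y+z-Az^{2k+1}+O(z^{2k+2})
\end{equation}
for some $A>0$ and some integer $k\geq1$, which we call its \textit{order}. The Poisson$(e)$ distribution is critical of order one.

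\begin{theorem}\label{th:general}
Let $\Pi$ be critical of order $k$, and put $I_k=\int_0^\infty(1+u^{2k+2})^{-1/2}\rmd u$. Then as $E\downarrow0$,
\[
\mu_\Pi((0,E])\sim\frac c2\left(\frac{2k+2}{A}\right)^{1/k}\left(\frac{\sigma I_k}{\sqrt2\,\log(1/E)}\right)^{2+2/k}.
\]
Moreover, critical distributions of every order exist.
\end{theorem}

Dyson's exponent $2$ appears as the limit $k\to\infty$. This is consistent with the fact that $F$ is the identity for the line graph.

All of the critical results come from one formula. Let $m$ be the integral of $\eta^2/(\lambda^2+\eta^2)$ against the spectral measure, and let $M$ be the function of Bordenave, Lelarge and Salez \cite{BLS} which governs the atom at zero. Theorem \ref{th:key} states that at or near criticality
\begin{equation}\label{eq:key_intro}
2\log(1/\eta)\sim\sigma\sqrt{\frac c2}\int_0^1\frac{\rmd q}{\sqrt{m-M(q)}}.
\end{equation}
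To prove it we study the logarithm of the cavity Green function at $i\eta$, whose law spreads over an interval of length $2\log(1/\eta)$. A smoothed distribution function of this law behaves like the trajectory of a particle in the potential $M$ with total energy $m$, and \eqref{eq:key_intro} computes its travel time.

The conservation of energy comes from an exact identity. Conservation laws of this kind are familiar from the zero temperature cavity equations for random matchings \cite{Wastlund,PW}. Here the kinetic term is quadratic in the law, and evaluating it requires knowing that the law is locally flat. We obtain this by following the child that dominates the cavity recursion. At criticality this produces a recurrent random walk, and flatness follows from the Liouville property, as in the classical proofs of renewal theorems \cite{Feller}. The use of a random walk on the logarithmic scale goes back to the work on the chain \cite{ER,KV}.

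\subsection{Outline}

Section \ref{sec:background} collects background on weighted trees and on the function $M$. In Section \ref{sec:log} we put the cavity equation on a logarithmic scale and derive the conservation law. In Section \ref{sec:local} we prove the ratio limit theorem and deduce \eqref{eq:key_intro}. Finally, Section \ref{sec:asymptotics} contains the proofs of Theorems \ref{th:main}, \ref{th:window} and \ref{th:general}.

\section{Background for the Cavity Method}\label{sec:background}

\subsection{Weighted Trees and Their Resolvents}\label{sec:trees}

In the unimodular Galton--Watson tree, the number of children of the root has law $\Pi$. Every other vertex independently has $n$ children with probability $g_n$, where $g(z)=\sum_ng_nz^n$ is given by \eqref{eq:fF}. We put i.i.d.\ copies of $t$ on the edges. We use the following standard facts, see \cite[Section 2]{Bordenave}. The weighted adjacency operator, defined on finitely supported functions, is almost surely essentially self-adjoint. If $\mu_\Pi$ denotes the expectation of its spectral measure at the root, then $\mu_\Pi=\mu_c$ when $\Pi$ is Poisson$(c)$. Since trees are bipartite, $\mu_\Pi$ is symmetric.

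Fix $\eta>0$. For the subtree of descendants of a non-root vertex, the diagonal entry of the resolvent at $i\eta$ at that vertex has the form $ix$, with $0<x\leq1/\eta$. The Schur complement formula gives the \textbf{cavity equation}
\begin{equation}\label{eq:cavity}
x=\Big(\eta+\sum_{j=1}^{\xi}t_j^2x_j\Big)^{-1}.
\end{equation}
Here $\xi$ has generating function $g$, the $x_j$ are copies of $x$, and all variables on the right are independent. The same formula at the root gives
\begin{equation}\label{eq:m}
m=m(\eta):=\int\frac{\eta^2}{\lambda^2+\eta^2}\,\mu_\Pi(\mathrm{d}\lambda)=\eta\,\E\Big[\Big(\eta+\sum_{j=1}^{\xi_0}t_j^2x_j\Big)^{-1}\Big],
\end{equation}
where $\xi_0$ has law $\Pi$. As $\eta\downarrow0$, $m(\eta)$ decreases to $\mu_\Pi(\{0\})$. Splitting the integral at $|\lambda|=E$ shows that, with $\ell=\log(1/E)$,
\begin{equation}\label{eq:tauber}
m(E\ell^{-3})-\ell^{-6}\leq\mu_\Pi([-E,E])\leq m(E\ell^{3})+\ell^{-6}.
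\end{equation}

\subsection{The Function $M$}\label{sec:M}

For $q,\tilde q\in[0,1]$ define
\begin{align*}
\Psi(q,\tilde q)&=G(1-q)+G(1-\tilde q)+c\,qf(q)+c\,\tilde qf(\tilde q)-c\,f(q)f(\tilde q)-1,\\
M(q)&=\Psi(q,f(q))=G(1-q)+G(1-f(q))+c\,qf(q)-1 .
\end{align*}
Using $G'(1-q)=cf(q)$ we find
\begin{equation}\label{eq:Mprime}
M'(q)=c\,f'(q)\,(q-F(q)),\qquad \Psi(q,\tilde q)-M(q)=c\int_{f(q)}^{\tilde q}f'(u)(u-f(q))\rmd u\leq0 .
\end{equation}

Suppose that $\Pi$ is critical. The decreasing function $f$ has a fixed point, which must be $y$. If $g_0=0$ then both $0$ and $1$ are fixed by $F$, so $g_0>0$. Also $g_0<1$, since $f$ is not constant. Hence $0<y<1$ and $f'<0$ on $(0,1)$. By uniqueness of the fixed point, $F(q)-q$ is positive on $[0,y)$ and negative on $(y,1]$. It is analytic at $y$ and its derivative vanishes there, which proves \eqref{eq:order}. By \eqref{eq:Mprime}, $M$ has a unique maximum at $y$, and
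\begin{equation}\label{eq:Mexp}
M(y)-M(y+z)\sim\frac{cA}{2k+2}\,z^{2k+2},\qquad z\to0 .
\end{equation}

\subsection{The Poisson Case}\label{sec:poisson}

For the Poisson$(c)$ law we have $f(q)=G(1-q)=e^{-cq}$, and $F'(q)=c\,ve^{-v}$ with $v=cf(q)$. Thus $F'\leq c/e$, and $F'$ takes each value at most twice. Let $y$ be the fixed point of $f$ and note that $-f'(y)=cy$ solves $(cy)e^{cy}=c$. There are three cases.

If $c<e$, then $y$ is the only fixed point of $F$ and $F'(y)<1$.

If $c=e$, then $F'<1$ except at $y=1/e$, so the law is critical. From
\[
f(y+z)=y-z+\tfrac e2z^2-\tfrac{e^2}6z^3+O(z^4)
\]
we get $k=1$ and $A=e^2/6$. Moreover $M(y)=3/e-1$.

If $c>e$, then $F'(y)>1$, so $F$ has a fixed point on each side of $y$. By Rolle's theorem it has exactly three fixed points, and $F'<1$ at the outer two. By \eqref{eq:Mprime}, $M$ is maximal at the outer two and $M(y)<\max M$.

We need one result on the atom. Leaf removal repeatedly deletes a vertex of degree one together with its neighbor. On the Erd\H{o}s--R\'enyi graph it leaves $(M(q)+o(1))N$ isolated vertices with high probability, where $q$ is the smallest fixed point of $F$ \cite{KS,AFP}; see also \cite{BG,BLS}. Each deletion preserves the nullity of the matrix, whatever the non-zero weights are. The portmanteau theorem therefore gives
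\begin{equation}\label{eq:KS}
\mu_c(\{0\})\geq\max M .
\end{equation}

\section{The Cavity Equation on a Logarithmic Scale}\label{sec:log}

\subsection{Construction}

In this section $\Pi$ and $\eta$ are arbitrary. Put
\[
X=\log x,\qquad W=\log t^2,\qquad L=\log(1/\eta),\qquad d(r)=L-|r| .
\]
Let $\nu$ be the law of $X$ and $T(s)=\P(X>s)$. Let $Z$ be the logarithm of a standard exponential variable, so that its density is $\gamma(z)=\exp(z-e^z)$. Both $|W|$ and $|Z|$ have exponential moments of some positive order. Primes on random variables denote copies, and all of these variables are independent.

We use two smoothed versions of $T$:
\begin{align*}
P(s)&=\P(X+Z>s)=\E[\exp(-e^s/x)],\\
Q(s)&=\P(X+W-Z>-s)=1-\E[\exp(-e^st^2x)] .
\end{align*}
The function $P$ decreases from $1$ to $0$, while $Q$ increases from $0$ to $1$. Taking Laplace transforms of $1/x$ in \eqref{eq:cavity} gives
\begin{equation}\label{eq:PQ}
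P(s)=\exp(-e^{s-L})\,f(Q(s)).
\end{equation}

\subsection{A Conservation Law}

The next result expresses $m$ through the behavior of $\nu$ near any pair of points $\pm r$.

\begin{proposition}\label{prop:conservation}
For every $r\in[-L,L]$,
\begin{equation}\label{eq:conservation}
m=\Psi(Q(r),Q(-r))+c\,R(r)+O(e^{-d(r)}),
\end{equation}
where the implied constant is at most an absolute multiple of $1+c$, and
\begin{align*}
R(r)&=-\E\big[J\cdot\big(T(-X'-W-Z+Z')-T(r-Z'')\big)\big],\\
J&=\1{X'+Z>-r}-\1{X'+W-Z'>-r}.
\end{align*}
\end{proposition}

\begin{proof}
Let $H(s)=\exp(-e^{s-L})G(1-Q(s))$. Writing $1/S=\int e^s\exp(-e^sS)\rmd s$ in \eqref{eq:m} gives $m=\int e^{s-L}H(s)\rmd s$. By \eqref{eq:PQ},
\[
-H'(s)=e^{s-L}H(s)+c\,P(s)Q'(s).
\]
Since $H(-\infty)=1$ and $H(\infty)=0$, integrating yields
\begin{equation}\label{eq:integrals}
c\int_{\R}PQ'=1-m,\qquad c\int_{-\infty}^{\pm r}PQ'=1-G(1-Q(\pm r))+O(e^{-d(r)}).
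\end{equation}

Now consider the event $B=\{X+X'+W+Z-Z'>0\}$, which we group in two ways. First, $-(X'+W-Z')$ has distribution function $Q$ and is independent of $X+Z$. Therefore
\[
\P(B)=\int_\R PQ',\qquad \P(B,\ X'+W-Z'>-r)=\int_{-\infty}^rPQ'.
\]
Second, $X'+Z$ has density $-P'$ and is independent of $X+W-Z'$. Therefore
\[
\P(B,\ X'+Z\leq-r)=-\int_{-\infty}^{-r}QP'=\int_{-\infty}^{-r}PQ'-P(-r)Q(-r).
\]
Integrating out $X$, and using $P(r)=\E[T(r-Z'')]$ and $\E[J]=P(-r)-Q(r)$, we also have
\[
\E[J\mathbf{1}_B]=\E[J\,T(-X'-W-Z+Z')]=P(r)\big(P(-r)-Q(r)\big)-R(r).
\]
Since $1=\1{X'+W-Z'>-r}+\1{X'+Z\leq-r}+J$, these three contributions add up to $\P(B)$. Multiplying by $c$ and using \eqref{eq:integrals} gives
\begin{align*}
m={}&G(1-Q(r))+G(1-Q(-r))+cP(r)Q(r)+cP(-r)Q(-r)\\
&-cP(r)P(-r)-1+cR(r)+O(e^{-d(r)}).
\end{align*}
Finally, $|P(\pm r)-f(Q(\pm r))|\leq e^{-d(r)}$ by \eqref{eq:PQ}.
\end{proof}

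\section{Local Behavior at Criticality}\label{sec:local}

\subsection{Main Result}

A \textit{critical sequence} is a sequence of pairs $(\Pi,\eta)$ such that $\eta\to0$, the laws $\Pi$ converge weakly to a critical law $\Pi_*$, and their means converge to the mean of $\Pi_*$. The law of $t$ is fixed. We drop the index of the sequence, mark the objects attached to $\Pi_*$ with a star, and write $y$ for the fixed point of $F_*$. Along such a sequence $f\to f_*$ and $M\to M_*$ uniformly on $[0,1]$, and $f'\to f_*'$ uniformly near $y$. ``Eventually'' means for all but finitely many terms.

\begin{theorem}\label{th:key}
Along any critical sequence, eventually $m>\max M$, and
\[
2L\sim\sigma\sqrt{\frac c2}\int_0^1\frac{\rmd q}{\sqrt{m-M(q)}}.
\]
\end{theorem}

Multiplying $t$ by a constant rescales the spectrum. This changes $L$ by a constant and does not change $\sigma$. We may therefore assume in this section that
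\begin{equation}\label{eq:centering}
\E[W]=2\,\E[Z].
\end{equation}

For a quantity that also depends on $r$, we write $o(1)$ if it tends to zero along every subsequence and for every choice of $r$ with $d(r)\to\infty$. By a diagonal argument this is equivalent to the following: for every $\eps>0$ there is a $D$ such that, eventually, the quantity is at most $\eps$ in absolute value for all $r$ with $d(r)\geq D$.

\subsection{The Plateau}

\begin{lemma}\label{lem:plateau}
Each of $T(r)$, $P(r)$ and $Q(r)$ equals $y+o(1)$.
\end{lemma}

\begin{proof}
With the inner limits taken along the sequence, let
\[
\overline p=\lim_{D\to\infty}\limsup\,T(-L+D),\qquad \underline p=\lim_{D\to\infty}\liminf\,T(L-D).
\]
The outer limits exist by monotonicity. The laws of $W$ and $Z$ are fixed, so the same two numbers are obtained if $T(s)$ is replaced by $P(s)$ or by $Q(-s)$. Evaluating \eqref{eq:PQ} at $s=L-D$ and at $s=-L+D$ gives $\underline p=f_*(\overline p)$ and $\overline p=f_*(\underline p)$. Hence both numbers are fixed by $F_*$ and equal $y$. The lemma follows since $T$, $P$ and $Q$ are monotone.
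\end{proof}

\subsection{Following the Dominant Child}

Let $\nu_r^{\pm}$ be the law of $X\mp r$, which describes $\nu$ as seen from the point $\pm r$. Put
\[
\omega(r)=\nu([r,r+1]).
\]

\begin{lemma}\label{lem:child}
Let $\varphi\geq0$ be continuous with compact support, let $0<\eps<1$, and define $\varphi_\eps(z)=\min_{|v|\leq\eps}\varphi(z+v)$. Along any subsequence with $d(r)\to\infty$, eventually
\begin{equation}\label{eq:child}
\int\varphi\rmd\nu_r^{\pm}\geq(1-\eps)\int\E[\varphi_\eps(-W-u)]\,\nu_r^{\mp}(\mathrm{d}u).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{eq:cavity} write $w_j=t_j^2x_j$. Call the child $j$ dominant if $\eta+\sum_{i\neq j}w_i\leq\eps w_j$. At most one child is dominant, and if $j$ is dominant then $|X+\log w_j|\leq\eps$. Summing over the choice of $j$ size-biases the number of children, and gives
\[
\int\varphi\rmd\nu_r^\pm\geq\E[\varphi_\eps(Y\mp r)\,\beta(Y)],\qquad
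\beta(s)=\sum_{n\geq1}ng_n\,\P(\eta+w_2+\dots+w_n\leq\eps e^{-s}),
\]
where $Y$ has the law of $-W-X$.

Let $s\mp r$ range over a compact set. Then $\eta e^s\to0$, and by Lemma \ref{lem:plateau}, for each fixed $n$,
\[
\P(w_2\leq\eps e^{-s}/n)=\P\big(X+W\leq-s+\log(\eps/n)\big)\to1-y,
\]
both uniformly in $s$. By Fatou's lemma,
\[
\liminf\,\inf_s\beta(s)\geq\sum_{n\geq1}ng_{*,n}(1-y)^{n-1}=-f_*'(y)=1 .
\]
It remains to note that $Y\mp r$ has the law of $-W-(X\pm r)$, and that $X\pm r$ has law $\nu_r^\mp$.
\end{proof}

Criticality enters through the value $1$ in the last display. It turns \eqref{eq:child} into a superharmonicity property, which forces $\nu$ to be locally flat.

\begin{proposition}[Ratio limit theorem]\label{prop:ratio}
For every continuous $\varphi$ with compact support,
\[
\int\varphi\rmd\nu_r^\pm=\omega(r)\Big(\int_\R\varphi(u)\rmd u+o(1)\Big).
\]
\end{proposition}

\begin{proof}
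Work along a subsequence with $d(r)\to\infty$. We first show that for every compact set $K$ there is a $C$ such that, eventually,
\begin{equation}\label{eq:harnack}
\nu_r^\pm(K)\leq C\,\omega(r).
\end{equation}
Let $B(u,\rho)=[u-\rho,u+\rho]$. If $w$ is in the support of $W$, then Lemma \ref{lem:child} shows that for every $u\in\R$ and $\rho>0$, eventually
\begin{equation}\label{eq:step}
\nu_r^\pm\big(B(-w-u,4\rho)\big)\geq\tfrac12\,\P(|W-w|\leq\rho)\,\nu_r^\mp\big(B(u,\rho)\big).
\end{equation}
The compositions of an even number of maps $u\mapsto-w-u$ are the translations by the group generated by the differences of points in the support of $W$. This group is dense by Assumption \ref{as:lattice}. Hence any $u$ can be sent into $(0,1)$ by an even number of such maps, and also by an odd number. Iterating \eqref{eq:step} with $\rho$ small enough gives $\nu_r^\pm(B(u,\rho))\leq C\nu_r^+((0,1))$. Now \eqref{eq:harnack} follows by compactness.

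If $\omega(r)=0$, then \eqref{eq:harnack} shows that there is nothing to prove. Otherwise, by \eqref{eq:harnack} we may pass to a further subsequence along which $\nu_r^\pm/\omega(r)$ converge vaguely to Radon measures $\Lambda^\pm$. Take limits in \eqref{eq:child}, using lower semicontinuity on the right, and then let $\eps\downarrow0$. This gives
\begin{equation}\label{eq:super}
\int\varphi\rmd\Lambda^\pm\geq\int\E[\varphi(-W-u)]\,\Lambda^\mp(\mathrm{d}u)
\end{equation}
for continuous $\varphi\geq0$ with compact support, and hence for all Borel $\varphi\geq0$.

Fix a continuous $\varphi\geq0$ with compact support and a sign, and let $\chi(v)=\int\varphi(u+v)\Lambda^\pm(\mathrm{d}u)$. This function is continuous and non-negative. Applying \eqref{eq:super} twice gives
\[
\chi(v)\geq\E[\chi(v+W'-W)].
\]
So $\chi$ evaluated along the random walk with steps $W'-W$ is a non-negative supermartingale, and converges almost surely. The walk is centered and non-lattice, so it visits every open interval infinitely often \cite{CF}. Therefore $\chi$ is constant.

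It follows that $\Lambda^\pm$ are translation invariant, and hence multiples of Lebesgue measure. The two multiples agree by \eqref{eq:super}. They equal $1$, since $\nu_r^+/\omega(r)$ gives mass one to $[0,1]$.
\end{proof}

\subsection{Uniform Bounds}

To apply Proposition \ref{prop:ratio} to functions without compact support we need a tail bound. We also need a lower bound on $\omega$ to absorb the error in \eqref{eq:conservation}. Both start from the mass placed near $L$ by finite subtrees.

\begin{lemma}\label{lem:boundary}
For every $D>0$ there is a $D'>D$ such that $\liminf\nu([L-D',L-D])>0$.
\end{lemma}

\begin{proof}
Recall that $0<g_{*,0}<1$, and choose $j\geq1$ with $g_{*,j}>0$. For fixed $n$, the tree defining $x$ is the full $j$-ary tree of depth $2n$ with probability bounded away from zero. Fix the weights on this tree and let $\eta\to0$. By induction in \eqref{eq:cavity}, at vertices of even height $\eta x\to1/a$, and at vertices of odd height $x/\eta\to b$. Here $a=1$ at the leaves, and
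\[
b=\Big(\sum_{i=1}^jt_i^2/a_i\Big)^{-1},\qquad a=1+\sum_{i=1}^jt_i^2b_i .
\]
Let $\tau$ be a median of $t^2$. With positive probability, $t^2\geq\tau$ on all edges directly below vertices of even height, and $t^2\leq\tau$ on all other edges. On this event the smallest value of $a$ increases by at least one every two levels, so that $n+1\leq a<\infty$ at the root. Since $X=L-\log a+o(1)$ there, it is enough to take $\log(n+1)>D+1$ and then $D'$ large.
\end{proof}

\begin{lemma}\label{lem:potter}
For every $\eps>0$ there are $C$ and $D$ such that, eventually, for all $r$ with $d(r)\geq D$ and all $u\geq0$,
\[
\omega(r)\geq C^{-1}e^{-\eps d(r)},\qquad \nu_r^\pm([-u,u])\leq Ce^{2\eps u}\,\omega(r).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:ratio} there is a $D$ such that, eventually, $\omega(s)\leq e^\eps\omega(r)$ whenever $d(r)\geq D$ and $|s\mp r|\leq1$. Chaining this inequality gives
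\begin{equation}\label{eq:chain}
\omega(s)\leq e^{\eps(|s\mp r|+2)}\omega(r)\qquad\text{if }d(r)\geq D\text{ and }d(s)\geq D .
\end{equation}
By Lemma \ref{lem:boundary} there is a point $s\in[L-D',L-D]$ at which $\omega(s)$ is bounded away from zero. It is within distance $d(r)+D'$ of $|r|$, so \eqref{eq:chain} gives the first bound.

If $d(s)<D$, then $d(r)\leq|s\mp r|+D$, and so $\omega(s)\leq1\leq Ce^{\eps|s\mp r|}\omega(r)$ by the first bound. Thus \eqref{eq:chain} holds for all real $s$, up to a constant factor. Summing over unit intervals gives the second bound.
\end{proof}

\subsection{The Equation of Motion}

\begin{proposition}\label{prop:motion}
We have $Q'(r)=(1+o(1))\,\omega(r)$, and
\[
m-M(Q(r))=\Big(\frac{c\sigma^2}{2}+o(1)\Big)\,Q'(r)^2 .
\]
\end{proposition}

\begin{proof}
Work along a subsequence with $d(r)\to\infty$, and write $\omega=\omega(r)$. By Lemma \ref{lem:potter}, eventually $\omega>0$, and $e^{-d(r)}=o(\omega^2)$. By Proposition \ref{prop:ratio},
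\begin{equation}\label{eq:linear}
\frac{T(r-z)-T(r)}{\omega}\to z\qquad\text{locally uniformly in }z .
\end{equation}

The function $u\mapsto\E[\gamma(u+W)]$ is continuous, has integral one, and decays exponentially. Proposition \ref{prop:ratio} and Lemma \ref{lem:potter}, with $\eps$ small, therefore give
\[
Q'(r)=\int\E[\gamma(u+W)]\,\nu_r^-(\mathrm{d}u)=(1+o(1))\,\omega .
\]

Next we compare $\Psi$ with $M$. By \eqref{eq:linear} and dominated convergence, again justified by Lemma \ref{lem:potter},
\[
Q(-r)-P(r)=\E[T(r-W+Z)-T(r-Z')]=\omega\,\big(\E[W]-2\E[Z]+o(1)\big).
\]
This is $o(\omega)$ by \eqref{eq:centering}. Hence $Q(-r)-f(Q(r))=o(\omega)$ by \eqref{eq:PQ}. Both $Q(-r)$ and $f(Q(r))$ tend to $y$, so the second formula in \eqref{eq:Mprime} gives
\begin{equation}\label{eq:PsiM}
\Psi(Q(r),Q(-r))=M(Q(r))+o(\omega^2).
\end{equation}

It remains to evaluate $R(r)$. Put $U=W+Z-Z'$ and $\Theta=|W|+|Z|+|Z'|+|Z''|$. Conditioning on $(W,Z,Z',Z'')$ and writing $X'=-r+u$, we have $R(r)=-\E[\mathcal I]$, where
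\[
\mathcal I=\int\big(\1{u>-Z}-\1{u>Z'-W}\big)\big(T(r-u-U)-T(r-Z'')\big)\,\nu_r^-(\mathrm{d}u).
\]
The integrand vanishes unless $|u|\leq\Theta$. By Lemma \ref{lem:potter},
\[
|\mathcal I|\leq\nu_r^-([-\Theta,\Theta])\,\nu_r^+([-2\Theta,2\Theta])\leq Ce^{6\eps\Theta}\omega^2,
\]
and $e^{6\eps\Theta}$ is integrable for small $\eps$. By Proposition \ref{prop:ratio} and \eqref{eq:linear},
\[
\frac{\mathcal I}{\omega^2}\to\int_{-Z}^{Z'-W}(u+U-Z'')\rmd u=\frac12\Big((Z-Z'')^2-(W-Z'-Z'')^2\Big).
\]
By \eqref{eq:centering}, both $Z-Z''$ and $W-Z'-Z''$ are centered. Their variances are $2\Var Z$ and $\sigma^2+2\Var Z$. Dominated convergence gives $R(r)=(\sigma^2/2+o(1))\omega^2$. Inserting this and \eqref{eq:PsiM} into \eqref{eq:conservation} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:key}]
Fix $\eps\in(0,1)$. By Proposition \ref{prop:motion} and Lemma \ref{lem:potter} there are $C$ and $D$ such that, eventually, for all $|r|\leq L-D$ we have $m>M(Q(r))$, $Q'(r)\geq C^{-1}e^{-d(r)}$, and
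\begin{equation}\label{eq:ode}
1-\eps\leq\sigma\sqrt{\frac c2}\,\frac{Q'(r)}{\sqrt{m-M(Q(r))}}\leq1+\eps .
\end{equation}
Let $q_\pm=Q(\pm(L-D))$. Integrating \eqref{eq:ode} gives
\begin{equation}\label{eq:time}
\Big|\sigma\sqrt{\frac c2}\int_{q_-}^{q_+}\frac{\rmd q}{\sqrt{m-M(q)}}-2(L-D)\Big|\leq2\eps L .
\end{equation}

Put $2\kappa=C^{-1}e^{-D-1}$. The lower bound on $Q'$ shows that $q_+\geq Q(L-D_1)+2\kappa$ for every $D_1\geq D+1$. Taking $D_1$ large and using Lemma \ref{lem:plateau}, we get $q_+\geq y+\kappa$ eventually. In the same way $q_-\leq y-\kappa$. In particular $m>M$ on $[y-\kappa,y+\kappa]$, and so $\liminf m\geq M_*(y)$.

Since $M\to M_*$ uniformly and $M_*$ has its unique maximum at $y$, the function $m-M$ is eventually bounded below by a positive constant outside $[y-\kappa,y+\kappa]$. Thus $m>\max M$, and extending the integral in \eqref{eq:time} to $[0,1]$ changes it by a bounded amount. As $L\to\infty$ and $\eps$ is arbitrary, the theorem follows.
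\end{proof}

\begin{remark}
The line graph is not critical in our sense, but it provides a check on the constants. There $G(z)=z^2$, $c=2$ and $M\equiv0$. The formula of Theorem \ref{th:key} then reads $m\sim\sigma^2/(4L^2)$, which agrees with \eqref{eq:dyson}.
\end{remark}

\section{Asymptotics of the Spectral Measure}\label{sec:asymptotics}

\subsection{At Criticality}

\begin{proof}[Proof of Theorem \ref{th:general}]
Apply Theorem \ref{th:key} with $\Pi$ fixed, and let $\Delta=m(\eta)-M(y)$. Then $\Delta>0$ for small $\eta$, and $\Delta\to0$ because the integral tends to infinity. Hence $\mu_\Pi(\{0\})=M(y)$. By \eqref{eq:Mexp},
\[
\int_0^1\frac{\rmd q}{\sqrt{\Delta+M(y)-M(q)}}\sim\frac{2I_k}{\sqrt\Delta}\left(\frac{(2k+2)\Delta}{cA}\right)^{1/(2k+2)} .
\]
Solving for $\Delta$ gives
\[
\Delta\sim c\left(\frac{2k+2}{A}\right)^{1/k}\left(\frac{\sigma I_k}{\sqrt2\,L}\right)^{2+2/k}.
\]
Now use \eqref{eq:tauber} with $\eta=E\ell^{\pm3}$. Then $L\sim\ell$, and the error $\ell^{-6}$ is negligible since $2+2/k\leq4$. By symmetry, $\mu_\Pi((0,E])$ is half of $\mu_\Pi([-E,E])-\mu_\Pi(\{0\})$. This proves the asymptotic formula.

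To construct a law of order $k$, let $f_0(q)=(1-q)/(1+q)$. This is an involution with fixed point $y=\sqrt2-1$, and $f_0'(y)=-1$. Set
\[
f=f_0+\eps p,\qquad p(q)=q(q-y)^{2k+1}.
\]
Then $g(z)=f(1-z)=\sum_{n\geq1}2^{-n}z^n+\eps p(1-z)$. Since $p(0)=0$ and $p(1)>0$, this is a probability generating function for small $\eps>0$. It arises from the degree law giving $n\geq1$ a mass proportional to $g_{n-1}/n$. We have $f(y)=y$ and $f'(y)=-1$. By the mean value theorem,
\[
F(q)-q=\eps f_0'(\zeta)\,p(q)+\eps\,p(f(q))
\]
for some $\zeta$ between $f_0(q)$ and $f(q)$. As $f$ is decreasing and $f_0'<0$, the right side is positive for $q<y$ and negative for $q>y$. Near $y$ it is asymptotic to $-2\eps y(q-y)^{2k+1}$. So the law is critical of order $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
By Section \ref{sec:poisson} we have $k=1$, $c=e$, $A=e^2/6$ and $M(y)=3/e-1$. The constant in Theorem \ref{th:general} is then $3\sigma^4I_1^4/e$, and $I_1=\Gamma(1/4)^2/(4\sqrt\pi)$.
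\end{proof}

\subsection{Away from Criticality}

Here the recurrent walk of Section \ref{sec:local} is replaced by a contraction.

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Fix $c\neq e$. Call $(p_+,p_-)$ a \textit{cycle} if $p_\pm=f(p_\mp)$, and call it \textit{stable} if $F'(p_-)=c^2p_+p_-<1$. By Section \ref{sec:poisson} there are finitely many cycles, and every unstable cycle has $M(p_-)<\max M$. Choose $\beta>0$ such that $c^2(p_++\beta)(p_-+\beta)<1$ for all stable cycles.

Let $K$ be a large integer, and divide $[L/4,3L/4]$ into $K$ intervals of length $2b$, where $b=L/(4K)$. For the midpoint $r$ of one of them, the functions $N_\pm(u)=\nu([\pm r-u,\pm r+u])$ satisfy
\[
N_+(b)+N_-(b)\leq2/K .
\]
In the next few lines $o(1)$ refers to $\eta\to0$ with $K$ fixed. For $|s\mp r|\leq b/2$, both $P(s)$ and $Q(-s)$ are within $2/K+o(1)$ of $T(\pm r)$. Moreover, $J=0$ unless $|X'+r|\leq|W|+|Z|+|Z'|$, so that
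\begin{equation}\label{eq:Rbound}
|R(r)|\leq\E[N_-(|W|+|Z|+|Z'|)] ,
\end{equation}
which is at most $2/K+o(1)$.

By \eqref{eq:PQ} and compactness, if $K$ is large and $\eta$ is small then $(T(r),T(-r))$ is as close as we like to a cycle $(p_+,p_-)$. By \eqref{eq:conservation}, $m$ is then as close as we like to $\Psi(p_-,p_+)=M(p_-)$. Since $m\geq\max M$ by \eqref{eq:KS}, the cycle is stable. We may therefore fix $K$ so that, for all small $\eta$,
\[
P(\pm r-b/2)\leq p_\pm+\beta
\]
for some stable cycle.

Let $D>0$ and $\alpha=\P(|Z|\leq D)$. For $0\leq u\leq b/2-D$, the relation $P(s)=\exp(-e^{s-L}-cQ(s))$ gives
\begin{align*}
\alpha N_\pm(u)&\leq P(\pm r-u-D)-P(\pm r+u+D)\\
&\leq(p_\pm+\beta)\Big(e^{-L/4}+c\,\big(Q(\pm r+u+D)-Q(\pm r-u-D)\big)\Big)\\
&\leq(p_\pm+\beta)\Big(e^{-L/4}+c\,\E\big[N_\mp(u+D+|W|+|Z|)\big]\Big).
\end{align*}
For $\rho>0$ let $S_\pm=\sup_{u\geq0}e^{-\rho u}N_\pm(u)$, which is at most one. Using the trivial bound $N_\pm\leq1$ when $u>b/2-D$, we obtain
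\[
S_\pm\leq a_\pm S_\mp+O\big(e^{-\rho b/2}+e^{-L/4}\big),\qquad a_\pm=\frac{c(p_\pm+\beta)}{\alpha}\,\E\big[e^{\rho(D+|W|+|Z|)}\big].
\]
Choose $D$ large and then $\rho$ small, so that $a_+a_-<1$ for every stable cycle and $e^{\rho(|W|+|Z|+|Z'|)}$ is integrable. Then $S_\pm=O(\eta^\theta)$ for some $\theta\in(0,1/4]$, and so $R(r)=O(\eta^\theta)$ by \eqref{eq:Rbound}.

Since $\Psi\leq\max M$ by \eqref{eq:Mprime}, and $d(r)\geq L/4$, Proposition \ref{prop:conservation} gives $m(\eta)\leq\max M+O(\eta^\theta)$. Together with \eqref{eq:KS}, this shows that
\begin{equation}\label{eq:atom}
\mu_c(\{0\})=\max M,
\end{equation}
and that $\mu_c((0,\eta])\leq m(\eta)-\mu_c(\{0\})=O(\eta^\theta)$.
\end{proof}

\subsection{The Critical Window}

\begin{proof}[Proof of Theorem \ref{th:window}]
Let $\eta=E\ell^{\pm3}$, with either sign. Along any sequence $E\downarrow0$, the pairs $(\mathrm{Poisson}(c),\eta)$ form a critical sequence with $L\sim\ell$. Formula \eqref{eq:atom} now holds for every $c$, including $c=e$. By \eqref{eq:tauber} and symmetry, it is enough to show that
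\begin{equation}\label{eq:goal}
e\,\ell^4\,(m-\max M)\to h(a).
\end{equation}

Let $y_c$ be the fixed point of $f$ and $\lambda=-f'(y_c)$. From $\lambda e^\lambda=c$ we get $\lambda^2-1=(a+o(1))\ell^{-2}$. The coefficient of $z^2$ in $F(y_c+z)$ is $\frac12f''(y_c)\lambda(\lambda-1)$, so
\[
F(y_c+z)-(y_c+z)=(a+o(1))\,\ell^{-2}z+O(\ell^{-2})z^2-\Big(\frac{e^2}6+o(1)\Big)z^3+O(z^4).
\]
By \eqref{eq:Mprime} it follows that, locally uniformly in $u$,
\[
e\,\ell^4\Big(M\big(y_c+\tfrac{u}{e\ell}\big)-M(y_c)\Big)\to\frac{au^2}2-\frac{u^4}{24}.
\]
It also follows that there are $C,\kappa>0$ such that $M(y_c)-M(y_c+z)\geq\kappa z^4$ whenever $|z|\geq C/\ell$ and $y_c+z\in[0,1]$. Indeed, for small $|z|$ this comes from the same expansion, and for the remaining $z$ from the uniform convergence of $M$. Consequently
\[
e\,\ell^4\Big(\max M-M\big(y_c+\tfrac u{e\ell}\big)\Big)\to V_a(u),
\]
and the left side is at least a fixed multiple of $u^4$ for large $|u|$. By dominated convergence, for each fixed $v>0$,
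\[
\frac{\sigma}{2\ell}\sqrt{\frac c2}\int_0^1\frac{\rmd q}{\sqrt{v/(e\ell^4)+\max M-M(q)}}\to\frac{\sigma}{\sqrt2}\int_0^\infty\frac{\rmd u}{\sqrt{v+V_a(u)}} .
\]
By \eqref{eq:h}, the limit is larger than one if $v<h(a)$ and smaller than one if $v>h(a)$. The left side is decreasing in $v$, and by Theorem \ref{th:key} it tends to one when $v$ is replaced by $e\ell^4(m-\max M)$. This proves \eqref{eq:goal}.
\end{proof}

\end{document}
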